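\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mcg}{\mathrm{MCG}}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\lk}{lk}

\title{The dimension of ending lamination space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gromov boundary of the curve graph of a closed orientable surface of genus $g\ge3$ has covering dimension $4g-7$. For $g\ge4$ it is not a N\"obeling space, which disproves a conjecture of Hensel and Przytycki and answers a question of Bestvina and Bromberg. We also show that every twist-free multicurve graph of such a surface has asymptotic dimension at least $4g-6$.
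\end{abstract}

\section{Introduction}

Let $S$ be a closed, connected, orientable surface of genus $g\ge3$. Masur and Minsky showed that the curve graph $\C(S)$ is Gromov hyperbolic~\cite{mm1}, and Klarreich identified its boundary with the space $\EL(S)$ of ending laminations~\cite{klarreich}. Curve graphs govern the coarse geometry of many other spaces attached to $S$. In particular, Vokes proved that twist-free multicurve graphs, such as the pants graph and the separating curve graph, are hierarchically hyperbolic with respect to projections to curve graphs of subsurfaces~\cite{vokes}. This determines the largest dimension of a quasiflat in such a graph, but not its asymptotic dimension. For $\C(S)$ itself the asymptotic dimension is finite~\cite{bellfujiwara}, and it is closely tied to the covering dimension of $\EL(S)$.

Two values have been proposed for this covering dimension. The sphere of projective measured laminations has dimension $2n+1$, where $n=3g-4$. Bestvina and Bromberg asked whether ending lamination spaces are N\"obeling spaces (see the introduction of~\cite{gabai}). Hensel and Przytycki proved this for the five-punctured sphere and conjectured it in general~\cite{hp}. Gabai proved it for all punctured spheres, and showed that $\EL(S)$ is $(n-1)$-connected and locally $(n-1)$-connected~\cite{gabai}. These results point to the value $3g-4$. On the other side, Gabai proved $\dim\EL(S)\le4g-5$, and Bestvina and Bromberg obtained the same bound for capacity dimension~\cite{bb}. Hamenst\"adt lowered the bound on covering dimension to $4g-6$, one less than the virtual cohomological dimension of the mapping class group, and expected this to be sharp~\cite{ham}.

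In this paper we compute the dimension. For $g\ge4$ it lies strictly between the two proposed values.

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $S$ be a closed, connected, orientable surface of genus $g\ge3$. Then $\dim\EL(S)=4g-7$, and $\EL(S)$ contains a compact set of this dimension.
\end{theorem}

Following~\cite{vokes}, a \emph{twist-free multicurve graph} is a connected graph of multicurves on which $\mcg(S)$ acts, whose adjacent vertices have bounded intersection number, and for which no annulus meets every vertex.

\begin{theorem}\label{thm:asdim}
Every twist-free multicurve graph of $S$ has asymptotic dimension at least $4g-6$.
\end{theorem}

With the upper bound of~\cite{bb}, this gives $4g-6\le\asdim\C(S)\le4g-4$. We do not determine which of these three values occurs, and we do not treat surfaces with punctures.

\begin{corollary}
If $g\ge4$, then $\EL(S)$ is not homeomorphic to a N\"obeling space of any dimension.
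\end{corollary}

\begin{proof}
Otherwise $\EL(S)$ contains a copy $K$ of the $j$-skeleton of a $(2j+2)$-simplex, where $j=4g-7$. Let $K^*\subset K\times K$ be the union of the products of disjoint simplices. The double cover defined by exchanging factors has Stiefel--Whitney class $w$ with $w^{2j}\ne0$~\cite{vankampen}. The map from filling projective measured laminations to $\EL(S)$ is proper, with compact convex fibres~\cite[Section~1]{gabai}. So $K$ has compact preimage $K'\subset\mathbb R^{6g-7}$, and by the Vietoris--Begle theorem $w^{2j}$ remains non-zero for the preimage of $K^*$ in $K'\times K'$. This preimage maps equivariantly to the sphere of dimension $6g-8$, by $(x,y)\mapsto(x-y)/\|x-y\|$. Hence $2j\le6g-8$, that is, $g\le3$.
\end{proof}

The proof uses chains in Teichm\"uller space which may be infinite, but which have bounded projection to $\C(S)$. Broaddus' generator for the homology of the curve complex lies in the fixed locus of a reflection. This locus has bounded projection, and the generator can be pushed to infinity inside it. That gives the upper bound (Section~\ref{sec:upper}). The main work is the lower bound, for which we show that reflections are the only source of such cancellation. This is done in Section~\ref{sec:length} by a Morse theoretic argument, equivariant under the stabiliser of a curve, and is extended to all bounded chains in Section~\ref{sec:complex} by a Baire category argument. The generator lies in the fixed loci of two different reflections, and the difference between the two ways of cancelling it is a class which survives. Section~\ref{sec:lower} turns this class into a compact subset of $\EL(S)$.

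The induction in Section~\ref{sec:length} is modelled on Harer's computation of the homotopy type of the curve complex~\cite{harer}, and uses Hatcher's surgery flows~\cite{hatcher,hv}. The passage between chains and the boundary at infinity adapts ideas of Bestvina and Mess~\cite{bm}.

\section{Preliminaries}

Homology has rational coefficients except in Theorem~\ref{thm:broaddus} and Section~\ref{sec:upper}.

\subsection{Curve complexes}

A \emph{marked surface} $X$ is a closed, connected, orientable surface $\hat X$ with a finite, possibly empty, set of marked points whose complement has negative Euler characteristic. Curves are essential, non-peripheral simple closed curves in this complement, up to isotopy. The simplices of the curve complex $\C(X)$ are the multicurves; we make no modification in complexity one. On cutting along a multicurve $c$, we collapse each boundary circle to a marked point, and call the resulting marked surfaces the \emph{pieces} of $c$. The link of $c$ is the join of the curve complexes of its pieces.

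For $X$ of genus $h$ with $b$ marked points, put $\nu(X)=2h-2$ if $b=0$, put $\nu(X)=b-4$ if $h=0$, and put $\nu(X)=2h-3+b$ otherwise. The reduced homology of $\C(X)$ is concentrated in degree $\nu(X)$~\cite{harer}. The pieces $P$ of a non-empty multicurve in a closed surface of genus $h$ satisfy
\begin{equation}\label{eq:pieces}
\sum_P(\nu(P)+1)\le\sum_P|\chi(P)|=2h-2 .
\end{equation}

We will often use the following standard fact~\cite[Section~2]{hv}.

\begin{lemma}\label{lem:link}
Let $K'$ be a full subcomplex of $K$. If $\lk(a)\cap K'$ is contractible for every simplex $a$ with no vertex in $K'$, then $K'\to K$ is a homotopy equivalence.
\end{lemma}

Usually $K'$ consists of the curves of $K$ which do not cross a fixed curve $e$, and is a cone on $e$. In that case $\lk(a)\cap K'$ is a cone as soon as $K$ contains a boundary curve of the subsurface filled by $a\cup e$.

\begin{lemma}\label{lem:mirror}
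Let $e$ be a curve and $a$ a non-empty multicurve, each of whose curves meets $e$ once or twice. A regular neighbourhood of $a\cup e$ has an orientation reversing involution fixing $e$ pointwise and preserving each curve of $a$. Each boundary circle of the neighbourhood runs either zero or two times along curves which meet $e$ once.
\end{lemma}

\begin{proof}
At each crossing, exchange the two half-edges of $a$. This is an automorphism of the graph $a\cup e$ which reverses all cyclic orders. It exchanges the two arcs of a curve meeting $e$ twice, and reverses the arc of a curve meeting $e$ once. The fixed points on the boundary of the neighbourhood are the midpoints of the sides of the reversed arcs. Each boundary circle contains zero or two fixed points.
\end{proof}

\subsection{Flat dimension}

Let $H$ be a group and $A$ a chain complex of $\Q H$-modules, bounded below. We write $\fd_HA\le j$ if $\mathrm{Tor}^{\Q H}_i(W,A)=0$ for all modules $W$ and all $i>j$. Equivalently, $A$ is quasi-isomorphic to a bounded below complex of flat modules which vanishes above degree $j$. For a simplicial complex we apply this to reduced chains, and for a pair to relative chains. A contractible complex satisfies every such bound.

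The bound $\fd\le j$ passes to subgroups, finite index overgroups, induced complexes, extensions and increasing unions. Flat dimension is subadditive under tensor products over products of groups. If $H$ acts through $H/Z$, then $\fd_HA\le\fd_{H/Z}A$ when $Z$ is finite, and $\fd_HA\le\fd_{H/Z}A+1$ when $Z$ is free. We will pass to finite index subgroups without comment.

\subsection{Teichm\"uller space and reflections}

Let $\T$ be Harvey's bordification of the Teichm\"uller space of $S$; see~\cite{harer,ivanov}. It is a contractible manifold with corners, of dimension $6g-6$, on which the extended mapping class group acts properly and cocompactly. It has a closed face $\T_c$ for each non-empty multicurve $c$, and $\T_{c'}\subseteq\T_c$ exactly when $c\subseteq c'$. The interior of $\T_c$ is an affine bundle over the Teichm\"uller space of $S\setminus c$.

A \emph{reflection} is the mapping class $r$ of an orientation reversing involution with non-empty fixed set. The fixed curves are its \emph{ovals}. The fixed set $\T_r\subset\T$ is a contractible manifold of dimension $3g-3$ with boundary $\T_r\cap\partial\T$. Let $\C_r$ be the fixed set of $r$ in $\C(S)$. We fix an invariant triangulation of $\T$ in which all $\T_c$ and $\T_r$ are subcomplexes.

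\begin{lemma}\label{lem:nerve}
There is an equivariant homotopy equivalence $\partial\T\to\C(S)$ which restricts to homotopy equivalences $\partial\T_r\to\C_r$. Also $\partial\T_c\simeq\lk(c)$.
\end{lemma}

\begin{proof}
Send a simplex of $\partial\T$ to the multicurve of the open face containing its interior. The preimage of the poset of multicurves containing $c$ is $\T_c$, which is contractible. If $rc=c$, then $\T_c\cap\T_r$ is also contractible, since its interior is an affine bundle over the fixed set of an involution of a Teichm\"uller space. All three statements follow from Quillen's fibre lemma.
\end{proof}

Let $a_1,\dots,a_{2g}$ be a chain of curves: consecutive curves meet once, and other pairs are disjoint. Nested proper subsets of the chain fill subsurfaces with disjoint boundaries. This defines a map to $\C(S)$ from the subdivided boundary of a $(2g-1)$-simplex. Let $\sigma$ be the resulting cycle.

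\begin{theorem}[Broaddus~\cite{broaddus}; see also~\cite{bbm}]\label{thm:broaddus}
The class of $\sigma$ generates the non-zero free abelian group $\tilde H_{2g-2}(\C(S);\Z)$ as an $\mcg(S)$-module.
\end{theorem}

Realise $S$ as the curve $y^2=\prod_{i=1}^{2g+2}(x-x_i)$, with $x_i$ real and increasing, and $a_i$ as the preimage of $[x_i,x_{i+1}]$. The two reflections $(x,y)\mapsto(\bar x,\pm\bar y)$ preserve each $a_i$. Therefore \emph{$\sigma$ lies in $\C_r$ for two distinct reflections $r$}.

\subsection{Coarse geometry}

Fix a torsion-free subgroup $\Gamma$ of finite index in $\mcg(S)$, a base curve $o$, and a $\Gamma$-equivariant map $\pi$ from simplices of $\T$ to curves. By cocompactness, $\pi$ coarsely agrees with the choice of a shortest curve. Moreover $\pi(\T_c)$ is uniformly close to $c$, and $\pi(\T_r)$ is uniformly close to the ovals of $r$. A simplex or chain is \emph{over} $A\subseteq\C(S)$ if $\pi$ sends its support into $A$. We write $A^{+C}$ for the $C$-neighbourhood of $A$, and $B_R$ for the ball of radius $R$ about $o$. \emph{Word distance} means combinatorial distance in $\T$.

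\begin{lemma}\label{lem:hull}
There is $C$ such that every finite reduced cycle of $\T$ over a set $A$ bounds a finite chain over the $C$-neighbourhood of the union of the geodesics joining points of $A$.
\end{lemma}

\begin{proof}
Push the cycle into the interior along an invariant collar, cone it to one of its points along Teichm\"uller geodesics, and take a simplicial approximation. Teichm\"uller geodesics project to uniform unparametrised quasigeodesics~\cite{mm1}.
\end{proof}

We use this lemma to build chain maps and chain homotopies one skeleton at a time. Each skeleton costs a bounded error. There are finitely many $\Gamma$-orbits of subcomplexes of given word diameter, so cycles of bounded word diameter can be given fillings of bounded word diameter.

\begin{lemma}\label{lem:finite}
For each $C_0$ there is $C_1$ with the following property. Let $A$ be a union of geodesics starting at $o$, and let $c$ be a multicurve at distance at least $C_1$ from $A$. Consider the simplices over $c^{+C_0}$ which are within word distance $\rho$ of a simplex over $A$. Their word diameter is bounded in terms of $\rho$ and $C_0$.
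\end{lemma}

\begin{proof}
Replace simplices by nearby markings. Let $x_1,x_2$ be two of those in question, within word distance $\rho$ of $x_1',x_2'$ over $A$. Let $Y$ be a proper subsurface. If $\partial Y$ is far from $c$, the Bounded Geodesic Image Theorem~\cite{mm2} bounds $d_Y(x_1,x_2)$. Otherwise $\partial Y$ is far from the quasiconvex set $A$, and the same theorem bounds $d_Y(x_1',x_2')$. So $d_Y(x_1,x_2)$ is bounded in terms of $\rho$ for every $Y$, including $S$. Now apply the distance formula~\cite{mm2}.
\end{proof}

Finally, fix a visual metric on $\EL(S)$, which is complete. For each vertex $x$ of $\T$, choose $p(x)\in\EL(S)$ such that $\pi(x)$ is uniformly close to a ray from $o$ to $p(x)$. This is possible because every curve is uniformly close to a bi-infinite geodesic.

\section{Sublevel sets of length functions}\label{sec:length}

For a curve $\alpha$, let $\D(\alpha)$ be the full subcomplex of $\C(S)$ on the curves which meet $\alpha$ at most twice. In this section we prove the following.

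\begin{theorem}\label{thm:flat}
If $H$ is the stabiliser of $\alpha$, then $\fd_H(\C(S),\D(\alpha))\le2g-2$.
\end{theorem}

We filter $\C(S)$ by intersection number with $\alpha$ and induct on genus. The induction requires a larger class of functions.

\subsection{Length functions}

Let $X$ be a marked surface and $\Theta\subset\hat X$ a finite graph whose vertices include the marked points. The \emph{length} $|\eta|$ of a path $\eta$ in general position is its number of intersections with $\Theta$. For a curve $w$, let $|w|$ be the least length in its homotopy class. For a marked point $q$, let $|q|$ be the least length of a loop around $q$. A representative of least length is \emph{taut}. By exchanging the sides of bigons, we may take taut representatives to be embedded, and any finite number of them to be pairwise in minimal position. We call $\Theta$ \emph{non-elementary} if one of its components has non-cyclic image in $\pi_1(\hat X)$.

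Let $K_{\le L}(X)$ and $K_{<L}(X)$ be the full subcomplexes of $\C(X)$ on the curves of length at most $L$, and less than $L$, respectively. Throughout this section, \emph{flat dimension is taken over an arbitrary group $H\le\mcg(X)$ which preserves lengths of curves}.

There are two operations on length functions. If we \emph{cut} along a taut multicurve, each piece inherits a graph. Curves in a piece keep their lengths, and each new marked point has the length of the corresponding curve. If we \emph{forget} a marked point, keeping it as a vertex of $\Theta$, the new length of a curve is the least length of a curve projecting to it.

\begin{lemma}\label{lem:group}
Each loop in $\Theta$, and each path in $\Theta$ joining marked points, has finite $H$-orbit up to homotopy. A multitwist in $H$ twists only about curves of length zero. If $X$ has genus at least $2$ and a single marked point, which lies in a non-elementary component of $\Theta$, then $H$ injects into $\mcg(\hat X)$.
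\end{lemma}

\begin{proof}
Intersection number with such a loop or path is at most a multiple of length. So the members of its orbit have bounded intersection with a fixed filling system, and are finite in number. A curve of positive length crosses one of these loops or paths essentially, which gives the second statement. For the third, a point-push in $H$ has a power centralising a non-cyclic subgroup of $\pi_1(\hat X)$, so it is trivial.
\end{proof}

\begin{lemma}\label{lem:geodesic}
Suppose $X$ has no marked points. There is a finite union $\mu$ of primitive closed geodesics, with positive integer multiplicities, such that $2|w|=i(w,\mu)$ for every curve $w$. If $\Theta$ is non-elementary, so is $\mu$.
\end{lemma}

\begin{proof}
De Graaf and Schrijver~\cite{dgs} prove that the edges of an Eulerian graph on a surface can be decomposed into closed curves $\mu_j$ such that every closed curve $w$, simple or not, has length $\sum_ji(w,\mu_j)$. Apply this after doubling every edge. If $\Theta$ is non-elementary, it carries a loop $\lambda$ with $i(\lambda,\lambda)>0$. Since $i(\lambda,\cdot)$ is at most a multiple of $i(\mu,\cdot)$, we get $i(\mu,\lambda)>0$ and then $i(\mu,\mu)>0$.
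\end{proof}

We regard $\mu$ as a graph by taking parallel copies of its components. We say that $\mu$ is \emph{generic at level $L$} if, for each component of $\mu$, all curves of length $L$ have the same intersection number with it. The level $L$ is \emph{exceptional} if some simple component of $\mu$ is disjoint from the others and has multiplicity $L/2$.

\begin{proposition}\label{prop:closed}
Let $\Sigma$ be a closed surface of genus $h\ge2$.
\begin{enumerate}
\item If $\mu$ is generic at a level $L>0$ which is not exceptional, then \[\fd(K_{\le L}(\Sigma),K_{<L}(\Sigma))\le2h-2.\]
\item For any non-elementary graph $\Theta$ and any $L\ge0$, we have $\fd K_{\le L}(\Sigma)\le2h-2$.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:flat} follows from (1) with $\mu=\alpha$, since every level is then generic and only $L=2$ is exceptional. We prove Proposition~\ref{prop:closed} by induction on $h$.

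\subsection{Three homotopy equivalences}

In this subsection $L>0$, and $K$ stands for either $K_{\le L}$ or $K_{<L}$. For a marked point $q$, let $K^q(X)\subseteq K(X)$ be obtained by deleting the curves which bound a disc containing $q$ and exactly one other marked point.

\begin{lemma}\label{lem:forget}
If forgetting $q$ gives a marked surface $X'$, then $K^q(X)\to K(X')$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Without the restriction on length, the fibre over an interior point of a simplex $c'$ is the Bass--Serre tree of $c'$~\cite[Section~7]{kls}. Its vertices are the multicurves mapping bijectively to $c'$, and an edge corresponds to pushing one curve across $q$. Our fibre is the subgraph spanned by the vertices in $K(X)$. It suffices to show that this is non-empty and connected.

Realise $c'$ tautly in $X'$. This gives a vertex $c_0$ of our fibre. Let $c$ be another, realised tautly in $X$. If $c$ meets $c_0$, they bound an innermost bigon in $X'$. Its side in $c_0$ is no longer than its side in $c$. Pushing $c$ across the bigon therefore gives an equal or adjacent vertex of our fibre with fewer intersections with $c_0$. Once $c$ is disjoint from $c_0$, it is equal or adjacent to $c_0$.
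\end{proof}

A \emph{disc curve} is a curve which bounds a disc in $\hat X$. It is \emph{short} if its length is less than $L$.

\begin{lemma}\label{lem:disc}
Suppose that every marked point has length at least $L$.
\begin{enumerate}
\item If there is a short disc curve, then $K(X)$ is contractible.
\item If there is none, and some disc curve of length $L$ is crossed by no other disc curve of length $L$, then $K_{\le L}(X)$ is contractible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta=\partial D$ be a taut representative of the disc curve in question. In (1), choose it so that $D$ has as few marked points as possible. An essential arc $\eta$ in $D$ divides $\delta$ into arcs $\delta_1,\delta_2$. Both smaller discs have boundary of length at least $L$, so
\begin{equation}\label{eq:arc}
|\eta|\ge L-|\delta_2|\ge|\delta_1|,\qquad |\eta|\ge L-|\delta_1|\ge|\delta_2|,
\end{equation}
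and the second inequality in each pair is strict in case (1).

To choose surgeries consistently, use geodesic representatives for a hyperbolic metric, and travel along $\delta$ from a generic base point. Given a simplex crossing $\delta$, let $\eta$ be its arc in $D$ whose second endpoint is reached first, and let $w$ be the curve containing $\eta$. The arc $\delta_1$ travelled between the endpoints of $\eta$ contains no other endpoint. Replacing $\eta$ by $\delta_1$ gives a closed curve $w'$ which is disjoint from the simplex and meets $\delta$ less often than $w$. Every face containing $w$ gives the same $w'$.

Performing the surgery on taut representatives and using \eqref{eq:arc} shows that $|w'|\le|w|$, strictly in case (1). The curve $w'$ is not null-homotopic, as otherwise $w$ would be isotopic into $D$. It is not peripheral in case (1), since $|w'|<L$. It is not peripheral in case (2), since $w$ would then be a disc curve of length $L$ crossing $\delta$. So $w'$ is a vertex of our complex. The surgery flow of~\cite[Section~2]{hv} now deformation retracts the complex onto the star of $\delta$.
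\end{proof}

\begin{lemma}\label{lem:annulus}
Let $\Sigma$ be closed, of genus at least $2$. Let $Q$ be an essential annulus with $\partial Q$ disjoint from $\Theta$, such that every arc crossing $Q$ has length at least $L/2$. Then $K_{<L}(\Sigma)$ is contractible. If $\Theta$ is non-elementary, so is $K_{\le L}(\Sigma)$.
\end{lemma}

\begin{proof}
The core $e$ of $Q$ has length zero. Let $a$ be a simplex of $K(\Sigma)$ all of whose curves cross $e$, realised tautly and in minimal position with $\partial Q$. Write $a=a_1\cup a_2$, where the curves of $a_i$ cross $Q$ exactly $i$ times. Outside $Q$, the curves of $a_1$ have length at most $L/2$ and those of $a_2$ have length zero. For $K_{<L}$, the first bound is strict and $a_2$ is empty. By Lemma~\ref{lem:mirror}, every essential boundary circle of a neighbourhood of $a\cup Q$ is a vertex of $K(\Sigma)$. By Lemma~\ref{lem:link}, it suffices to find one.

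Suppose that all the boundary circles bound discs. Each disc has at most two sides in $a_1$, so every component of $\Sigma\setminus(Q\cup a_2)$ is a disc or an annulus. For $K_{<L}$, this makes $\Sigma$ a torus. For $K_{\le L}$, it is impossible because a non-elementary component of $\Theta$ lies in $\Sigma\setminus(Q\cup a_2)$.
\end{proof}

\subsection{Surfaces with marked points}

From now on we assume Proposition~\ref{prop:closed} in genus less than $h$.

Let $X$ have genus at least $2$, and let $\Theta_p$ be the component of $\Theta$ containing a marked point $p$. The \emph{width} of $p$ is $\infty$ if $\Theta_p$ is non-elementary, and $0$ if it lies in a disc. Otherwise $\Theta_p$ lies in an essential annulus whose boundary misses $\Theta$, and the width is the least number of intersections with $\Theta_p$ of an arc crossing the annulus.

\begin{lemma}\label{lem:marked}
Let $X$ have genus less than $h$ and at least one marked point. Suppose that all marked points have length at least $L>0$. If $X$ has genus at most $1$, or some marked point $p$ has width greater than $L/2$, then $\fd K_{\le L}(X)\le\nu(X)$.
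\end{lemma}

\begin{proof}
Write $K=K_{\le L}$. We induct on the number of marked points, and may assume by Lemma~\ref{lem:disc} that there is no short disc curve.

For a sphere with three marked points, $K(X)$ is empty and $H$ is finite. For a torus with one, $K(X)$ is discrete. By Lemma~\ref{lem:group}, $H$ is then either finite or virtually generated by a twist about a curve of length zero, and such a twist acts freely on the other curves. In both cases the bound holds.

Suppose that $X$ has genus at least $2$ and one marked point. Then $K(X)\simeq K(\hat X)$ by Lemma~\ref{lem:forget}. If the width is finite, this is contractible, by Lemma~\ref{lem:annulus} applied to $K_{<L+1}$. If it is infinite, Lemma~\ref{lem:group} and Proposition~\ref{prop:closed}(2) give the bound.

In the remaining cases, forget a marked point $q$, other than $p$, to obtain $X'$. Since there are no short disc curves, the marked points of $X'$ still have length at least $L$. The kernel of $H\to\mcg(X')$ is free, so Lemma~\ref{lem:forget} and induction give
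\[\fd K^q(X)\le\nu(X')+1=\nu(X).\]
The other vertices $\beta$ of $K(X)$ have length $L$, and no two are adjacent. The link of $\beta$ is $K(X_\beta)$, where $X_\beta$ is obtained by collapsing the twice-marked disc bounded by $\beta$. This collapse does not decrease the width of $p$. By Lemma~\ref{lem:group}, the stabiliser of $\beta$ acts on $X_\beta$ with finite kernel. So $\fd(K(X),K^q(X))\le\nu(X_\beta)+1=\nu(X)$.
\end{proof}

\subsection{Necklaces}

Fix $\Sigma$, $\mu$ and $L$ as in Proposition~\ref{prop:closed}(1). A \emph{level multicurve} is one whose curves all have length $L$. A \emph{region} is a piece of a non-empty level multicurve. We also regard a region $X$ as an open subset of $\Sigma$, bounded by a level multicurve $\partial X$. It has genus less than $h$. Its graph consists of the arcs and closed curves of $\mu\cap X$; components of $\mu$ lying in $\partial X$ affect no lengths in $X$ and are discarded.

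\begin{definition}
A region $X$ is a \emph{necklace} if the arcs of $\mu\cap X$ can be partitioned into \emph{bands} as follows. Each band consists of $L/2$ arcs, counted with multiplicity, homotopic to one simple arc. These simple arcs can be made disjoint from each other and from the closed curves of $\mu\cap X$.
\end{definition}

In a necklace, two ends of bands arrive at each marked point, so the bands and marked points form disjoint cycles.

\begin{lemma}\label{lem:dichotomy}
If a region $X$ is a necklace of genus at least $2$, then $K_{<L}(X)$ is contractible. For every other region, $\fd K_{\le L}(X)\le\nu(X)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disc}, we may assume that there is no short disc curve. Then Lemma~\ref{lem:forget}, applied repeatedly, gives $K_{<L}(X)\simeq K_{<L}(\hat X)$ in genus at least $2$. If $X$ is a necklace, we may replace its arcs by disjoint parallel ones without changing lengths. A cycle of bands is then essential in $\hat X$, since otherwise it would be surrounded by a curve of length zero. Lemma~\ref{lem:annulus} gives the first statement.

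For the second, Lemma~\ref{lem:marked} allows us to assume that $X$ has genus at least $2$ and that all widths are at most $L/2$. As there are no short disc curves, each component $\Theta_p$ lies in an essential annulus $Q$ which meets no other component. Cutting $Q$ along a crossing arc gives a disc with boundary of length at least $L$. So the width is exactly $L/2$. Call a crossing arc of length $L/2$ a \emph{gate}, and consider gates up to isotopy in the complement of the marked points.

By \eqref{eq:arc}, an essential arc in a disc with boundary of length $L$ has length at least $L/2$. If equality holds, its endpoints divide the boundary into two arcs of length $L/2$. It follows that any two gates $\tau,\tau'$ are disjoint in minimal position: otherwise $\tau'$ would contain two essential arcs of the disc $Q\setminus\tau$. So the gates cut $Q$ into discs $D_1,\dots,D_s$, each containing a marked point and having boundary of length $L$.

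Suppose that, for every such annulus, each $D_i$ contains just one marked point. The $L$ ends of arcs at that point account for all intersections of $\mu$ with $\partial D_i$. Thus the arcs crossing a gate join the two neighbouring marked points and form a band, and $X$ is a necklace.

Otherwise some $\partial D_i$ is a disc curve. We claim that no disc curve $w=\partial E$ of length $L$ crosses it. The curves of $\partial Q$ have length zero, so contain no essential arc of $E$, and we may assume $w\subset Q$. If $w$ crosses no gate, the claim is clear. If it crosses a gate $\tau$, then $\tau\cap E$ is a single arc, of length $L/2$, dividing $w$ into two arcs of length $L/2$. Replacing $\tau\cap E$ by each of these gives two gates. Hence $w$ bounds a union of consecutive discs $D_j$, which proves the claim. By Lemma~\ref{lem:disc}(2), $K_{\le L}(X)$ is contractible.
\end{proof}

Call a level multicurve \emph{reduced} if none of its pieces has a short disc curve.

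\begin{lemma}\label{lem:union}
Let $c$ be a reduced level multicurve. Let $X$ and $X'$ be necklaces with boundaries in $c$ which have a piece of $c$ in common. Then $X\cup X'$ is a necklace.
\end{lemma}

\begin{proof}
By genericity, a component of $\mu$ which misses one curve of length $L$ misses them all. So each curve of $c$ inside $X$ crosses the bands of $X$ exactly twice, and $c$ cuts these bands into bands for the pieces in $X$. Two of these bands in the same piece cannot be homotopic. Indeed, they would account for all the arcs at two marked points, which would then be surrounded by a disc curve of length zero. Thus the bands in a piece are precisely its homotopy classes of arcs. In particular, $X$ and $X'$ define the same bands in their common pieces.

Each curve $u$ of $c$ inside $X\cup X'$ lies inside $X$ or inside $X'$, together with its adjacent pieces. So arcs in one band remain parallel on passing through $u$, and arcs in different bands do not cross there. The bands in the pieces therefore join up into disjoint simple bands in $X\cup X'$, which miss the rest of $\mu$. If one of them closed up, it would be a simple component of $\mu$ of multiplicity $L/2$, disjoint from the others. This is excluded, as $L$ is not exceptional. Hence all bands end on the boundary of $X\cup X'$. In particular this boundary is non-empty, and $X\cup X'$ is a necklace.
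\end{proof}

\subsection{Completion of the induction}

\begin{proof}[Proof of Proposition~\ref{prop:closed}]
(1) For a level multicurve $c$, let $E(c)$ be the quotient of the chain complex of $K_{\le L}(\Sigma)$ spanned by the simplices containing $c$. There is an equivariant exact sequence
\[0\to C_*(K_{\le L},K_{<L})\to\bigoplus_{|c|=1}E(c)\to\bigoplus_{|c|=2}E(c)\to\cdots,\]
where here $|c|$ counts curves. Exactness is checked one simplex at a time. So $C_*(K_{\le L},K_{<L})$ is quasi-isomorphic to the total complex $T$ of the later terms. In $T$, the term of $c$ is the tensor product, over the pieces $P$ of $c$, of the reduced chain complexes of $K_{\le L}(P)$ shifted up by one. It is acyclic if $c$ is not reduced, by Lemma~\ref{lem:disc}.

Let $T'$ be the subcomplex formed by the terms for which $c$ contains the boundary of a necklace of genus at least $2$. Consider a term of $T/T'$. By Lemma~\ref{lem:group}, the stabiliser of $c$ acts faithfully on the union of the pieces. By Lemma~\ref{lem:dichotomy} and \eqref{eq:pieces}, the term has flat dimension at most $2h-2$ over this stabiliser. Filtering by the number of curves gives $\fd(T/T')\le2h-2$.

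It remains to show that $T'$ is acyclic, for which no equivariance is needed. Well-order the necklaces of genus at least $2$ so that those of larger complexity come first. Filter $T'$ by the first necklace $X$ with $\partial X\subseteq c$. Write $c=c_0\cup a$, where $a$ consists of the curves inside $X$, and filter further by the number of curves in $c_0$. Fix $X$, and fix $c_0$ containing $\partial X$ but not the boundary of any earlier necklace. The corresponding summand of the graded complex consists of the terms $c_0\cup a$ which still do not contain the boundary of an earlier necklace $X'$.

Every excluded $c_0\cup a$ fails to be reduced. Indeed, $\partial X'$ has a curve inside $X$, and $X'\not\subseteq X$ by our ordering. If $c_0\cup a$ were reduced, Lemma~\ref{lem:union} would make $X\cup X'$ a necklace, earlier than $X$ and with boundary in $c_0$.

The excluded terms are therefore acyclic, and we may restore them without changing homology. Now $a$ ranges over all level multicurves in $X$, including the empty one. By the exact sequence above, applied in $X$, the total complex is quasi-isomorphic to a tensor product having the reduced chain complex of $K_{<L}(X)$ as a factor. This is acyclic by Lemma~\ref{lem:dichotomy}.

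(2) By Lemma~\ref{lem:geodesic}, after doubling lengths, we may replace $\Theta$ by a non-elementary $\mu$. By Lemma~\ref{lem:group}, we may assume that $H$ fixes each component of $\mu$. Replace the multiplicities $n_j$ by $Mn_j+(L+1)^j$, with $M$ large. The old complex $K_{\le L}$ is a sublevel complex of the new function, and the new function is generic at all the levels involved. We induct on these levels. At level zero the complex is either a cone on a boundary curve of the subsurface filled by $\mu$, or is empty; in the second case $\mu$ fills and $H$ is finite. At an exceptional level the complex is contractible by Lemma~\ref{lem:annulus}. At any other level, (1) applies.
\end{proof}

\section{An associated chain complex}\label{sec:complex}

\subsection{Definition and flat dimension}

Let $\F$ be the mapping cone of
\[\bigoplus_rC_*(\T_r,\partial\T_r)\to C_*(\T,\partial\T),\]
where $r$ ranges over all reflections. An element of $\F_j$ is a pair $(x_0,(x_r))$, where $x_0$ is a relative $j$-chain of $\T$ and $x_r$ is a relative $(j-1)$-chain of $\T_r$. There are finitely many conjugacy classes of reflections, and the centraliser of $r$ acts cocompactly on $\T_r$. So $\F$ is a finite complex of finitely generated free $\Q\Gamma$-modules.

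\begin{theorem}\label{thm:Fflat}
If $H\le\Gamma$ fixes a curve $\alpha$, then $\fd_H\F\le2g$.
\end{theorem}

\begin{lemma}\label{lem:other}
The complex $\C_r$ has no homology above degree $2g-2$. If $\alpha$ is not an oval of $r$, and $H\le\Gamma$ fixes $\alpha$ and commutes with $r$, then $\fd_H\C_r\le2g-2$.
\end{lemma}

\begin{proof}
Let $R=S/r$, which may be non-orientable, and let $O$ be the set of ovals, with $k$ elements. Then $\C_r$ is a simplicial complex whose vertices are the $r$-orbits of curves which form multicurves. They are the ovals, the preimages of essential arcs of $R$, and the preimages of non-peripheral curves of $R$. Here we allow one-sided curves and omit boundaries of M\"obius bands.

For $J\subseteq O$, let $A_J$ be the full subcomplex on the vertices which are not ovals and are disjoint from $J$. Thus $A_O=\C(R)$. If $J\ne O$, then $A_J$ is contractible. Indeed, its subcomplex of arcs is contractible~\cite{hatcher}; so is the link there of any system of curves, being a join of arc complexes; and Lemma~\ref{lem:link} applies. Filtering by the set of ovals in a simplex shows that the reduced chain complex of $\C_r$ is equivariantly quasi-isomorphic to that of $\C(R)$, shifted up by $k$.

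A maximal system of $t$ two-sided and $u$ one-sided curves cuts $R$ into $g-1$ pairs of pants. So $3g-3=k+2t+u$, and also $u\le g+1-k$. Hence $t+u\le2g-1-k$, that is, $k+\dim\C(R)\le2g-2$. This proves the first statement, and for the second it suffices to show $\fd_H\C(R)\le\dim\C(R)$.

Let $b$ be a finite $r$-invariant set of curves properly containing $O$. Either the subsurface filled by $b$ has a boundary curve which is not an oval, or only finitely many mapping classes commute with $r$ and preserve $b$. This is because, in the absence of such a boundary curve, the stabiliser of $b$ consists virtually of multitwists in the ovals, and $r$ inverts these. Taking $b=O\cup\alpha\cup r\alpha$, we see that $H$ is finite, in which case we are done, or virtually fixes a vertex $e$ of $\C(R)$. Consider the simplices $a$ for which some vertex of $\C(R)$ crosses neither $a$ nor $e$. They form a contractible subcomplex, by Lemma~\ref{lem:link}. All other simplices have finite stabiliser in $H$, by taking $b=O\cup e\cup a$. This gives the bound.
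\end{proof}

\begin{lemma}\label{lem:sym}
The inclusions induce a quasi-isomorphism $\bigoplus_r\tilde C_*(\C_r)\to\tilde C_*(\D(\alpha))$, where $r$ ranges over the reflections having $\alpha$ as an oval.
\end{lemma}

\begin{proof}
A curve of an $r$-invariant multicurve which crosses $\alpha$ is itself invariant, and meets the ovals exactly twice. So $\C_r\subseteq\D(\alpha)$. In each of these complexes, the simplices $a$ for which $a\cup\alpha$ does not fill $S$ form a contractible subcomplex, by Lemma~\ref{lem:link}. It remains to show that each other simplex $a$ of $\D(\alpha)$ lies in exactly one $\C_r$. The involution of Lemma~\ref{lem:mirror} extends over the complementary discs of $a\cup\alpha$, giving such a reflection. Any other induces the same automorphism of the graph $a\cup\alpha$, so is the same mapping class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Fflat}]
By Lemma~\ref{lem:nerve}, $\F$ is quasi-isomorphic to the cone of $\bigoplus_r\tilde C_*(\C_r)\to\tilde C_*(\C(S))$, shifted up by one. The reflections having $\alpha$ as an oval give a subcomplex, whose flat dimension is at most $2g-1$ by Lemma~\ref{lem:sym} and Theorem~\ref{thm:flat}. The quotient is the sum of the remaining complexes $\tilde C_*(\C_r)$, shifted up by two. It has flat dimension at most $2g$ by Lemma~\ref{lem:other}.
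\end{proof}

\subsection{Infinite chains}

A \emph{family} is a collection $\mathcal I$ of subsets of $\Gamma$ which contains the finite sets and is closed under subsets, finite unions and right translations. The functions $\Gamma\to\Q$ with support in $\mathcal I$ form a right module $M_{\mathcal I}$. The complex $\F^{\mathcal I}=M_{\mathcal I}\otimes_\Gamma\F$ consists of possibly infinite chains, with supports prescribed by $\mathcal I$. Let $\mathcal B$ be the family of sets with bounded image in $\C(S)$. We call the elements of $\F^{\mathcal B}$ \emph{bounded chains}.

\begin{proposition}\label{prop:baire}
For every family $\mathcal I\subseteq\mathcal B$, the map $H_{2g}(\F^{\mathcal I})\to H_{2g}(\F^{\mathcal B})$ is injective.
\end{proposition}

\begin{proof}
Suppose $\mathcal I\ne\mathcal B$. We find a strictly larger family $\mathcal I'\subseteq\mathcal B$ such that $M_{\mathcal I'}/M_{\mathcal I}$ is induced from a subgroup which virtually fixes a curve. Theorem~\ref{thm:Fflat} then gives $H_{2g+1}(\F^{\mathcal I'}/\F^{\mathcal I})=0$. The proposition follows by transfinite induction, as homology commutes with increasing unions.

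Let $\Xi$ be the space of ultrafilters on $\Gamma$ which contain a member of $\mathcal B$ and no member of $\mathcal I$. It is non-empty, locally compact and Hausdorff. Its compact open sets are the sets $\{\omega:A\in\omega\}$ with $A\in\mathcal B$, and such a set is empty exactly when $A\in\mathcal I$.

Fix a marking $m$. Let $\mathcal Y(\omega)$ be the set of subsurfaces $Y$ such that $d_Y(m,\gamma^{-1}m)$ tends to infinity along $\omega$. For each $Y$, the condition $Y\in\mathcal Y(\omega)$ is closed. Also $\mathcal Y(\omega\gamma)=\gamma^{-1}\mathcal Y(\omega)$, and $S\notin\mathcal Y(\omega)$. By Behrstock's inequality~\cite{behrstock}, members of $\mathcal Y(\omega)$ are pairwise nested or disjoint, so their number is uniformly bounded.

Moreover, $\mathcal Y(\omega)$ is non-empty. If not, a diagonal argument over the countably many subsurfaces gives an infinite sequence of markings with bounded projection to each subsurface. This contradicts compactness of the hierarchical boundary of $\mcg(S)$~\cite{dhs}.

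By Baire's theorem there is a non-empty compact open set $U=\{\omega:A\in\omega\}$ and a non-empty set $\mathcal Y_0$ contained in $\mathcal Y(\omega)$ for all $\omega\in U$. Choose these with $\mathcal Y_0$ as large as possible. If $U\cap U\gamma$ is non-empty, then this set and $\mathcal Y_0\cup\gamma^{-1}\mathcal Y_0$ have the same property. So $\gamma$ lies in the stabiliser $H$ of $\mathcal Y_0$. In other words, $A\cap A\gamma\in\mathcal I$ for every $\gamma\notin H$. If $\mathcal I'$ is generated by $\mathcal I$ and $A$, it follows that $M_{\mathcal I'}/M_{\mathcal I}$ is induced from $H$. Finally, $H$ preserves the multicurve bounding the members of $\mathcal Y_0$.
\end{proof}

\begin{corollary}\label{cor:class}
There is a bounded relative $2g$-cycle $\zeta$ of $(\T,\partial\T)$ which is non-zero in $H_{2g}(\F^{\mathcal B})$.
\end{corollary}

\begin{proof}
Let $r,r'$ be distinct reflections with $\sigma\subset\C_r\cap\C_{r'}$. By Lemma~\ref{lem:nerve}, $\sigma$ gives finite relative $(2g-1)$-cycles in $\T_r$ and $\T_{r'}$. These are homologous in $(\T,\partial\T)$, and are non-zero there by Theorem~\ref{thm:broaddus}. The two cycles, together with a homology between them, form a cycle $z\in\F_{2g}$. It is non-zero in $H_{2g}(\F)$, since its component in $H_{2g-1}(\T_r,\partial\T_r)$ is non-zero. By Proposition~\ref{prop:baire}, it is non-zero in $H_{2g}(\F^{\mathcal B})$.

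Poincar\'e duality for locally finite homology gives
\begin{equation}\label{eq:kill}
H^{\mathrm{lf}}_{2g-1}(\T_r,\partial\T_r)\cong H^{g-2}(\T_r)=0,
\end{equation}
since $g\ge3$, and likewise for $r'$. All chains in $\T_r$ and $\T_{r'}$ are bounded. So we can subtract from $z$ the boundary of a bounded chain to remove its components in $\T_r$ and $\T_{r'}$. What remains is $\zeta$.
\end{proof}

\subsection{Control on fillings}

\begin{proposition}\label{prop:control}
There is $C$ with the following property. Let $A\subset\C(S)$ be a bounded union of geodesics starting at $o$. If a $2g$-chain $y$ of $\F^{\mathcal B}$ lies over $A$ and is a boundary, then it is the boundary of a chain over $A^{+C}$.
\end{proposition}

\begin{proof}
Call a chain \emph{near} if it lies within some finite word distance of the simplices over $A$. By Proposition~\ref{prop:baire}, $y=\partial x$ for a near chain $x=(x_0,(x_r))$. The constants $C_1,C_2,C_3$ below do not depend on $A$ or $x$.

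\emph{Step 1: the fixed loci.} Suppose that the ovals of $r$ are at distance at least $C_1$ from $A$, where $C_1$ is large. Then $x_r$ is a relative $2g$-cycle, and by Lemma~\ref{lem:finite} it is finite, of word diameter bounded independently of $r$. We have $H_{2g}(\T_r,\partial\T_r)=0$ by Lemmas~\ref{lem:nerve} and~\ref{lem:other}. By cocompactness, $x_r$ bounds a relative chain of word diameter bounded independently of $r$. Subtracting the resulting boundary in $\F^{\mathcal B}$, we may assume that all these $x_r$ vanish. The chain $x$ is still near.

\emph{Step 2: the faces.} Regard $x_0$ as an absolute chain. Its boundary is the sum of a chain over $A^{+C_2}$ and a near $2g$-chain $w$ in $\partial\T$. So $\partial w$ lies over a uniform neighbourhood of $A$. Call a multicurve \emph{outer} if all its curves are at distance at least $C_3$ from $A$, where $C_3$ is large compared with $C_2$.

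We clear $w$ from the open faces of outer multicurves $c$, in increasing order of the number of curves. When we reach $c$, the part of $w$ in its open face is a relative cycle of $(\T_c,\partial\T_c)$. By Lemma~\ref{lem:finite}, its word diameter is bounded independently of $c$. By Lemma~\ref{lem:nerve} and \eqref{eq:pieces}, $H_{2g}(\T_c,\partial\T_c)=0$. So we can push this part into $\partial\T_c$ by a homology of bounded word diameter. We do this simultaneously for all $c$ with the same number of curves, and subtract these homologies from $x_0$. This does not change $x_0$ as a relative chain. After at most $3g-3$ rounds, $x_0$ is still near, and its absolute boundary lies over a uniform neighbourhood $A'$ of $A$.

\emph{Step 3: the interior.} Define a chain map $\varrho$ on the subcomplex generated by the supports of $x_0$ and $\partial x_0$. It is the identity on simplices over $A'$ and their faces. It sends each other vertex to a vertex of a simplex over $A$, at bounded word distance. It is extended over the remaining simplices by Lemma~\ref{lem:hull}. Since $\varrho$ moves simplices a bounded word distance, it applies to infinite chains. Since $A$ is uniformly quasiconvex, its image lies over $A^{+C}$ for a uniform $C$. Finally $\partial\varrho(x_0)=\partial x_0$, so we may replace $x_0$ by $\varrho(x_0)$.
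\end{proof}

\section{The lower bounds}\label{sec:lower}

Put $k=4g-6$. We first dualise the results of Section~\ref{sec:complex}.

\begin{proposition}\label{prop:cycles}
There are a $k$-cocycle $\zeta^*$ on $\T$ with support over a bounded set, finite $k$-chains $Y_j$ in $\T$, and a compact set $\Lambda\subseteq\EL(S)$, such that:
\begin{enumerate}
\item $\zeta^*(Y_j)=1$ for all $j$;
\item the distance from $o$ to the image of $\partial Y_j$ in $\C(S)$ tends to infinity;
\item $p(x)\in\Lambda$ for every vertex $x$ of every $\partial Y_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Enlarge the constant $C$ of Proposition~\ref{prop:control} so that the differential of $\F$ moves supports by at most $C$ in $\C(S)$. For $A$ as in that proposition, let $V_A$ be the space of all $2g$-chains of $\F^{\mathcal B}$ over $A$. As a product of copies of the discrete field $\Q$, it is linearly compact. Its continuous functionals are the finitely supported cochains. Let $Z_A\subseteq V_A$ be the subspace of boundaries. By Proposition~\ref{prop:control}, $Z_A$ is the intersection of $V_A$ with the image of a linearly compact space, so it is closed. If $A$ is contained in a ball $B$, then $V_A/Z_A\to V_B/Z_B$ is therefore a closed embedding, and continuous functionals extend along it.

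Fix $R_0$ large, so that $\zeta$ lies over $B_{R_0-2C}$, and put $R_j=R_0+10Cj$. We construct finitely supported cochains $\ell_j$ over $B_{R_j+C}$, with $\ell_j(\zeta)=1$, whose coboundaries vanish over $B_{R_j}$. Corollary~\ref{cor:class} provides $\ell_0$.

Given $\ell_j$, let $W_j\subset\C(S)$ be the finite image of the support of $\delta\ell_j$. Its points are at distance between $R_j$ and $R_j+2C$ from $o$. Let $A$ be the union of the geodesics which start at $o$, lie in $B_{R_{j+1}+C}$, and avoid $W_j^{+C}$. The coboundary $\delta\ell_j$ vanishes over $A^{+C}$, so $\ell_j$ vanishes on $Z_A$ by Proposition~\ref{prop:control}. Let $\ell_{j+1}$ be an extension of $\ell_j|_{V_A}$ to a continuous functional on $V_B/Z_B$, where $B=B_{R_{j+1}+C}$. It has the required properties, because $A$ contains $B_{R_0-2C}$.

The part of the support of $\ell_{j+1}$ outside $B_{R_j+C}$ is not over $A$. So every geodesic from $o$ to a point of $W_{j+1}$ passes uniformly close to $W_j$. Consider the finite set of points $p(x)$, for vertices $x$ within a fixed word distance of the support of $\delta\ell_j$. In the visual metric, the $(j+1)$-st of these sets lies in an exponentially small neighbourhood of the $j$-th. Their union is thus totally bounded, and its closure $\Lambda$ is compact.

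Now restrict $\ell_j$ to $C_*(\T,\partial\T)$. The cells dual to the simplices not in $\partial\T$ form an equivariant deformation retract of $\T$. On this retract, $\zeta$ becomes a cocycle and $\ell_j$ becomes a finite chain, both of degree $6g-6-2g=k$, and the coboundary of $\ell_j$ becomes the boundary of this chain. Transferring them to $\T$ by equivariant cellular maps gives $\zeta^*$ and $Y_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asdim}]
Let $\G$ be a twist-free multicurve graph. There are coarsely Lipschitz maps $\T\to\G\to\C(S)$ whose composition is at bounded distance from $\pi$. Suppose $\asdim\G\le k-1$. A uniformly bounded cover of multiplicity at most $k$ and large Lebesgue number gives a simplicial map $\psi$ from $\T$ to a complex of dimension at most $k-1$. The preimages of simplices have uniformly bounded images in $\C(S)$.

Lemma~\ref{lem:hull} gives a chain map $\theta$ from the image of $\psi$ back to $\T$, and a chain homotopy $h$ between the identity and $\theta\psi$ which moves supports a bounded distance in $\C(S)$. As $\psi$ vanishes on $k$-chains, $\zeta^*=\delta(\zeta^*h)$. The cochain $\zeta^*h$ has support over a bounded set. So for large $j$ we get $\zeta^*(Y_j)=\zeta^*h(\partial Y_j)=0$, contradicting Proposition~\ref{prop:cycles}.
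\end{proof}

\begin{proposition}\label{prop:lower}
The compact set $\Lambda$ has dimension at least $4g-7$.
\end{proposition}

\begin{proof}
Suppose $\dim\Lambda\le k-2$. Take a finite open cover of $\Lambda$ by sets of diameter at most $\epsilon$, whose nerve has dimension at most $k-2$. For large $j$, the map $p$ sends the vertices of the star of each vertex of $\partial Y_j$ into one member of the cover. This gives a simplicial map $\psi$ from the support of $\partial Y_j$ to the nerve, with $\psi(\partial Y_j)=0$ for dimension reasons.

To each member of the cover, assign a vertex of $\T$ far along a ray towards a point of that member. Lemma~\ref{lem:hull} extends this to a chain map $\theta$, and gives a chain homotopy $h$ between the inclusion and $\theta\psi$. At each step we fill a cycle over a set whose pairwise Gromov products at $o$ are large. If $\epsilon$ is small and $j$ is large, these fillings therefore miss the support of $\zeta^*$. Then $Y_j-h(\partial Y_j)$ is a cycle on which $\zeta^*$ takes the value $1$. This is impossible, as $\T$ is contractible.
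\end{proof}

\section{The upper bound}\label{sec:upper}

In this section coefficients are integral.

\begin{lemma}\label{lem:top}
There is $C$ such that every $(4g-5)$-cocycle on $\T$, with support over a set $A$, is the coboundary of a cochain with support over $A^{+C}$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, we must fill a locally finite relative $(2g-1)$-cycle $y$ of $(\T,\partial\T)$ within bounded distance of its image in $\C(S)$. The complex $C_*(\T,\partial\T)$ is free and finitely generated over $\Z\Gamma$, and is exact below degree $2g-1$. So in degree $2g-1$ there is an equivariant projection onto the cycles, of the form $1-s\partial$. By Theorem~\ref{thm:broaddus}, the finite cycles are generated over $\Z\Gamma$ by boundaries and by finitely many cycles, each lying in some $\T_r$.

Apply the projection to $y$, one simplex at a time. This shows that $y$ is homologous to a sum $\sum_ry_r$, where $y_r$ is a locally finite relative cycle in $\T_r$, and that all the chains involved lie within bounded word distance of $y$. By \eqref{eq:kill}, which holds integrally, each non-zero $y_r$ bounds a locally finite relative chain in $\T_r$. The loci $\T_r$ form a locally finite collection and have uniformly bounded images in $\C(S)$. So the sum of these chains is the required filling.
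\end{proof}

\begin{proposition}\label{prop:upper}
We have $\check H^{4g-6}(\EL(S),A;\Z)=0$ for every closed set $A\subseteq\EL(S)$.
\end{proposition}

\begin{proof}
Represent a class by an Alexander--Spanier cocycle $\phi$ which vanishes locally at each point of $A$. Let $U(\xi,t)$ be the set of points of $\C(S)\cup\EL(S)$ whose Gromov product with $\xi$ at $o$ is at least $t$. For each $\xi\in\EL(S)$, choose $t(\xi)>0$ so that $\delta\phi$ vanishes on tuples from $U(\xi,t(\xi))$. Require also that $\phi$ vanishes on these tuples if $\xi\in A$, and that $U(\xi,t(\xi))$ misses $A$ if $\xi\notin A$.

Fix $T$ large compared with the hyperbolicity constant and the errors in Lemmas~\ref{lem:hull} and~\ref{lem:top}. Put $U_j(\xi)=U(\xi,t(\xi)+jT)$ and $O_j=\bigcup_\xi U_j(\xi)$. Let $\hat A$ be the union of $o$ and the rays from $o$ to $A$.

After ordering the vertices of $\T$, we have a simplicial cochain $p^*\phi$. It is a cocycle over $O_1$, and it vanishes over $O_1\cap\hat A^{+T/2}$. Let $\psi$ be equal to $p^*\phi$ over $O_2$ and zero elsewhere. The support of $\delta\psi$ is uniformly close to the complement of $O_2$, and is at distance at least $T/3$ from $\hat A$. By Lemma~\ref{lem:top}, $\delta\psi=\delta\chi$ for a cochain $\chi$ which vanishes over $O_3$ and over $\hat A^{+T/4}$. So the cocycle $\psi-\chi$ equals $p^*\phi$ over $O_3$, and vanishes over $\hat A^{+T/4}$. Lemma~\ref{lem:hull} gives a chain contraction of $\T$ which moves each simplex uniformly close to its geodesics to $o$. Composing $\psi-\chi$ with it, we obtain $\psi-\chi=\delta\omega$, where $\omega$ vanishes over $\hat A^{+T/8}$.

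We now return to $\EL(S)$. Choose a locally finite open cover $\{V_i\}$ with $V_i\subseteq U_5(\xi_i)$. For each $\xi$, choose a vertex $s(\xi)$ of $\T$ near the ray to $\xi$, lying over $U_4(\xi_i)$ whenever $\xi\in V_i$. By local finiteness, we can take its distance from $o$ to be a locally bounded function of $\xi$. Extend $s$ by Lemma~\ref{lem:hull} to a chain map on tuples of dimension at most $4g-5$.

Tuples from $V_i$ are sent by $s$ to chains over $U_3(\xi_i)$, and then by $p$ to tuples from $U_0(\xi_i)$. Assign to a tuple the full simplex on the intersection of the sets $U_0(\xi_i)\cap\EL(S)$ for which $V_i$ contains it. This is an acyclic carrier for both $p\circ s$ and the identity. If $V_i$ meets $A$, then $\xi_i\in A$ and $\phi$ vanishes on the carriers of tuples from $V_i$. Hence $\phi$ is cohomologous, relative to $A$, to $s^*p^*\phi$, which locally equals $\delta(s^*\omega)$. Finally, $s$ sends tuples close enough to a point of $A$ to chains uniformly close to the ray to that point. So $s^*\omega$ vanishes locally at each point of $A$, and the class of $\phi$ is zero.
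\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $\EL(S)$ is separable, metrisable and finite dimensional~\cite{gabai}. By Alexandroff's theorem, its covering dimension equals its integral cohomological dimension~\cite[Appendix]{nagami}. This is at most $4g-7$ by Proposition~\ref{prop:upper}. Proposition~\ref{prop:lower} gives the opposite inequality, and the compact subset.
\end{proof}

\end{document}
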